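# Nonlinear Landau damping near the Maxwellian for the Vlasov–Poisson system in $\mathbb R^3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove nonlinear asymptotic stability of the homogeneous Maxwellian for the unscreened Vlasov–Poisson system on $\mathbb R^3_x\times\mathbb R^3_v$. The perturbations are small, localized and of finite regularity, and have zero charge, dipole moment and momentum. The electric field decays like $t^{-3/2}(\log t)^{-1/2}$ in $L^\infty$ and like $(\log t)^{-5/4}$ in $L^2$, and the distribution scatters to free transport.

## 1. Introduction

Let $\mu(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$. We study solutions $F=\mu+f$ of

$$\partial_tF+v\cdot\nabla_xF+E\cdot\nabla_vF=0,\qquad E=\nabla\Delta^{-1}\rho,\qquad \rho=\int_{\mathbb R^3} f\,dv,\qquad x\in\mathbb R^3. \tag{1.1}$$

Landau [12] predicted the damping of $E$ from the linearized equation.

**Previous results.** On the torus, nonlinear damping was proved by Mouhot and Villani [14]; see [1, 11] for Gevrey data. In the whole space with a *screened* interaction, it was proved by Bedrossian, Masmoudi and Mouhot [2], and at low regularity by Han-Kwan, Nguyen and Rousset [5]. Huang, Nguyen and Xu [8] obtained sharp rates and the two-dimensional case.

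Without screening, the uniform Penrose condition fails at low frequency. The linearized field then contains Langmuir waves [3, 4, 6, 13, 16], whose damping rate for the Maxwellian is of order $|k|^{-3}e^{-1/(2|k|^2)}$. Nonlinear stability of a homogeneous state has been proved for the Poisson equilibrium, whose heavy tail produces the much stronger damping $e^{-t|k|}$. This is due to Ionescu, Pausader, Wang and Widmayer [10], with a second proof in [15] and a two-dimensional version in [9]. T. Nguyen [17] treated dispersive plasma oscillations for the relativistic Vlasov–Klein–Gordon system with compact velocity support. The Maxwellian problem for (1.1) is recorded as open in [18], and to our knowledge it has remained so.

**Theorem.** *There are $N\in\mathbb N$ and $\kappa_0>0$ such that for every $\varepsilon_1>0$ there is $\varepsilon>0$ with the following property. Suppose that $f_0$ is real and*

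$$|\partial_{x,v}^\alpha f_0|\le\varepsilon\langle x\rangle^{-N}\langle v\rangle^N\mu(v)\quad(|\alpha|\le N),\qquad \iint(1,x,v)f_0\,dx\,dv=0. \tag{1.2}$$

*Then (1.1) has a global classical solution with $f(0)=f_0$, and*

$$|E(t,x)|+|\rho(t,x)|\le\frac{\varepsilon_1\langle t,x\rangle^{-3/2}}{\log^{1/2}(2+t+|x|)},\qquad \|E(t)\|_{L^2}\le\frac{\varepsilon_1}{\log^{5/4}(2+t)}.$$

*Moreover, there is $f_\infty$ such that*

$$|f(t,x+tv,v)-f_\infty(x,v)|\le\varepsilon_1\langle t\rangle^{-\kappa_0/2}e^{-|v|^2/4}.$$

*The solution is unique among classical solutions with $\langle v\rangle^4f\in L^\infty_{loc}L^2$ and $E\in C_tL^2\cap L^\infty_{loc}W^{1,\infty}$.*

The seven moment conditions say that the undamped oscillation at $k=0$ is not excited. They hold, for example, for neutral data that are even in $(x,v)$. We do not treat data violating them, and we do not optimize $N$. The rates are those of a linear Langmuir wave with amplitude of order $|k|$, of which only the frequencies $|k|\lesssim(\log t)^{-1/2}$ survive until time $t$.

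**Method.** A particle resonating with the wave $t^{-3/2}e^{i\phi}$ changes its velocity by about $1/t$, and hence its position by about $1$. The problem is therefore critical. We combine two estimates for the nonlinear source.

1. It is Lipschitz, with a small power gain, in a norm adapted to the damping rate (Section 4). For resonant particles the gain comes from a nondegenerate oscillatory integral.
2. It preserves regularity along the level sets of $\phi$, with an arbitrarily small power loss (Section 6). The reason is that $\phi$ is convex, so a line is tangent to at most one level set.

The gain pays for the loss in a space defined by approximation with regular functions.

The use of characteristics together with a space-time resolvent follows [5]. The moment identities of Section 2.3 are adapted from [15, 9]. Our norms are modelled on Bourgain's $X^{s,b}$ spaces, and Lemma 4.1 is a localized velocity averaging lemma. Section 7 uses the classical idea of nonlinear interpolation.

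## 2. Setup

### 2.1 Conventions

Put $\sigma=7/4$. The constants $a_0$ (Section 2.2) and $\theta$ (Proposition 4.2) are small and absolute. We choose successively

$$c\ll\theta,\qquad \kappa_0=c/8,\qquad \delta\text{ small},\qquad N\text{ large},\qquad T_0\text{ large},\qquad \varepsilon\text{ small},$$

each depending on the preceding ones. Constants $C$ in exponents do not depend on $\delta,N,T_0,\varepsilon$. In Section 4 they do not depend on $c$ either. Implicit constants do not depend on $T_0,\varepsilon$.

When a scale $T$ is under discussion, $A\preceq B$ means $A\lesssim_eT^eB$ for every $e>0$, and *negligible* means $O(T^{-100})$. A function has *cost $R$* in the variables $w$ if
$$|\partial_w^\alpha u|\lesssim_\alpha T^CR^{|\alpha|}$$
for all $\alpha$. For expressions containing $f_0$ we require this only for $|\alpha|\le N$. We use two standard facts.

* A localized function of cost $R$ has negligible Fourier transform beyond frequency $RT^\delta$.
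* If a smooth function has cost $R$ and is bounded by $B\ge T^{-C}$ on a ball of radius $1/R$, then $|\partial^\alpha u|\preceq BR^{|\alpha|}$ at the centre (Landau–Kolmogorov interpolation). Different variables may have different costs.

We translate time so that **the datum is given at $t=T_0$**. We write $p=(t,x)$ and $\zeta=(\tau,k)$, and $\tilde u(\zeta)$ is the space-time Fourier transform. The radial cutoff $\eta$ equals $1$ on the unit ball and vanishes outside its double. *Scales* are dyadic numbers $S,T\ge T_0/4$. Set

$$\Omega_S=\{S/4\le|p|\le4S,\ t\ge-2S/\log S\}.$$

Fix $\chi_S\in C_c^\infty(\Omega_S\cap\{S/2\le|p|\le2S\})$ with $|\partial^\alpha\chi_S|\lesssim(S^{-1}\log S)^{|\alpha|}$ and $\sum\chi_S=1$ near $\{t\ge T_0\}$. For $0\le h\le1/S$ let $\chi_S^h=e^{-ht}\chi_S$.

### 2.2 The dielectric function

For $\operatorname{Im}\tau\le0$ let

$$D(\tau,k)=1+\int_0^\infty te^{-i\tau t-|k|^2t^2/2}dt=1+|k|^{-2}J(z),\qquad z=\tau/|k|.$$

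If $\mu_1$ is the one-dimensional Gaussian, then $J(z)=\int u^2\mu_1(u)(u^2-z^2)^{-1}du$ for $\operatorname{Im}z<0$. For real $z$, $\operatorname{Im}J=-\sqrt{\pi/2}\,ze^{-z^2/2}$, and $J(0)=1$. Thus $J$ omits $(-\infty,0]$. Integration by parts gives the differentiable expansion $J\sim-z^{-2}-3z^{-4}-\cdots$.

For $|\xi|\le5a_0$, the equation $\operatorname{Re}D(\omega,\xi)=0$ therefore defines a smooth, uniformly convex function $\omega(\xi)=1+\frac32|\xi|^2+O(|\xi|^4)$. Near the $\tau$-axis we use the coordinates

$$\zeta=\nu(-\omega(\xi),\xi),\qquad d\zeta\approx|\nu|^3d\nu\,d\xi .$$

On $\mathcal B=\{|\xi|\le3a_0,\ \frac12\le|\nu|\le2\}$, homogeneity of $D-1$ and Taylor's formula give, for small $h\ge0$,

$$D(\tau-ih,k)=1-\nu^{-2}+i\,\mathrm{sgn}(\nu)\,\nu^{-2}\gamma(\xi)+ih\,d,\qquad \gamma(\xi)=\sqrt{\tfrac\pi2}\,\frac{\omega}{|\xi|^3}e^{-\omega^2/(2|\xi|^2)}, \tag{2.1}$$

where $d$ is smooth and close to $2\nu^{-3}$. Note that $|\partial^\alpha\gamma|\lesssim(\log T)^{2|\alpha|}(\gamma+1/T)$. Put

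$$\mathcal D=(i\tau+|k|)^2D=(i\tau+|k|)^2+n(z),\qquad n(z)=(1+iz)^2J(z).$$

Since $|n|\approx1$, we obtain

$$|\mathcal D(\tau-ih,k)|\approx\big||\nu|-1\big|+\gamma(\xi)+h\ \text{ on }\mathcal B,\qquad |\mathcal D(\tau-ih,k)|\approx\langle\zeta\rangle^2\ \text{ off }\mathcal B. \tag{2.2}$$

Let $\Gamma_a=\{t>0,\ x/t=\nabla\omega(\xi),\ |\xi|\le a\}$. On $\Gamma_{5a_0}$ this relation defines $\xi(p)$, and we set

$$\phi(p)=\xi(p)\cdot x-t\,\omega(\xi(p)),\qquad \nabla_p\phi=(-\omega(\xi(p)),\xi(p)).$$

The phase $\phi$ is homogeneous of degree one, and $\phi\approx-t$. Along a line $(s,x_0+sv)$, inside $\Gamma_{5a_0}$,

$$|\phi'|\ge\tfrac12\ \text{ if }|v|\le10\ \text{(slow lines)},\qquad \phi''\approx|v|^2/s\ \text{ if }|v|\ge10\ \text{(fast lines)}. \tag{2.3}$$

A fast line meets the cone in at most one segment, on which $|p|$ is comparable to the distance from the line to the origin. If $\phi$ has a critical point there, we denote it by $p_*$, its time by $s_*$, and the critical value by $\Theta$. Then $|\xi(p_*)|\ge1/|v|$.

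### 2.3 The fixed point equation

Given a field $E$, let $f$ and $f^{lin}$ vanish in the far past along each trajectory and solve

$$(\partial_t+v\cdot\nabla_x+E\cdot\nabla_v)(\mu+f)=\delta_{t=T_0}f_0,\qquad(\partial_t+v\cdot\nabla_x)f^{lin}=-E\cdot\nabla\mu .$$

Define

$$m_j=\int v^{\otimes j}(f-f^{lin})\,dv,\qquad \mathcal N(E)=\big(m_0,\ m_1,\ m_2-E\otimes E+\tfrac12|E|^2I\big).$$

Let $\rho_0,j_0$ be the density and current of $f_0$. By (1.2) and repeated integration in the coordinate directions, $\rho_0$ and $\operatorname{div}j_0$ are double divergences of tensors that are $O(\varepsilon\langle x\rangle^{-N/2})$ together with $N/2$ derivatives. Hence

$$\rho^0:=1_{t\ge T_0}\,\eta(t-T_0)\big(\rho_0-(t-T_0)\operatorname{div}j_0\big)=\nabla^2:Q^0$$

for such a tensor $Q^0$. Let $Q^1,Q^2$ be its first two classical time derivatives on $t>T_0$. Put

$$\Sigma^0=(\rho^0,-\operatorname{div}Q^1,Q^2),\quad \mathsf L=(\partial_t+|\nabla|)^2,\quad \mathsf P\Sigma=|\nabla|^2\Sigma_0-2|\nabla|\operatorname{div}\Sigma_1+\nabla^2:\Sigma_2 .$$

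For $\Sigma$ supported in $t\ge T_0$, define $\mathcal E(\Sigma)=\nabla\Delta^{-1}\rho$, where $\rho$ is the causal solution of

$$D\rho=\rho^0+\mathsf L^{-1}\mathsf P(\Sigma-\Sigma^0). \tag{2.4}$$

We shall solve $\Sigma=\mathcal N(\mathcal E(\Sigma))$.

Since $1/D-1=-n/\mathcal D$, the field $\mathcal E(\Sigma)$ is the sum of $E^0=\nabla\Delta^{-1}\rho^0$ and of multipliers

$$\mathfrak m=P(k)/\mathcal D\quad\text{or}\quad\mathfrak m=P(k)\,n/\mathcal D$$

applied to components of $\Sigma,\Sigma^0,Q^0$. Here $P$ is homogeneous of degree one and smooth away from $0$. The field $E^0$ is supported in $T_0\le t\le T_0+2$ and is $O(\varepsilon\langle x\rangle^{-4})$ with $N/4$ spatial derivatives.

### 2.4 Norms

Set

$$M_T(\zeta)=\frac{|\mathcal D(\tau-i/T,k)|}{\langle k\rangle\min(1,|\zeta|+1/T)},\qquad \|u\|_{X_T}=\|M_T^{1/2}\tilde u\|_2,$$

$$\|u\|_{Y_T}^2=\int M_T^{-1}\big(|\tilde u|^2+1_{\mathcal B}T^{-2}|\partial_\nu\tilde u|^2\big)\,d\zeta .$$

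We have $M_T\gtrsim1/T$ and $M_T(\zeta+\zeta')\lesssim M_T(\zeta)\langle T\zeta'\rangle^C$. So multiplication by $\chi_T^h$ has norm $\preceq1$ on $X_T$. On functions supported in $\Omega_T$, the $Y_T$ norm is equivalent to the dual norm of $X_T$.

To accommodate the jump of $E^0$, let $\|u\|_{X_T^\flat}$ be the infimum of $\|u_1\|_{X_T}+\|u_2\|_{X_T}$ over decompositions $u=u_1+1_{t\ge T_0}u_2$ with $u_i$ supported in $\Omega_T$.

## 3. Trajectories

Let $\operatorname{kick}(u)$ be the supremum of $|\int_Iu(s,x_0+sv)\,ds|$ over all lines and all intervals $I$.

**Definition.** Let $\kappa\in\{\kappa_0,1/8\}$. A field $E=\sum_SE_S$ is *$\kappa$-admissible* if $E_S=W_S+U_S$, with both terms supported in $\Omega_S$, and the following hold.

* **(A1)** $W_S=S^{-3/2}\operatorname{Re}(e^{i\phi}A_S)$, where $A_S$ is supported in $\{p\in\Gamma_{a_0}:\gamma(\xi(p))\le S^{2\delta-1}\}$, $|A_S|\le(\log S)^{-1/2}$, and $|\partial^\alpha A_S|\lesssim S^{(2c-1)|\alpha|}$.
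* **(A2)** For $|\beta|\le4$, $|\partial_x^\beta U_S|\lesssim S^{-3/2-\kappa}$ and $\operatorname{kick}(\partial_x^\beta U_S)\lesssim S^{-1-\kappa}$.

These conditions are convex.

Consider the integral of $W_S$, or of a spatial derivative of $W_S$, along a line. The part where $|\phi'|\ge S^{-1/3}$ contributes $O(S^{-9/8})$, by integration by parts. The rest is an arc of length $O(S^{2/3})$, on which $A_S$ varies by $O(S^{2c-1/3})$. By (2.3) and van der Corput's lemma, it contributes $O(S^{-1}(\log S)^{-1/2})$.

For a trajectory $p(s)=(s,x(s))$, with $x'=v$ and $v'=E$, put
$$b=T_0+\min|p(s)|,\qquad \varrho(s)=b+|s|,\qquad\bar\mu(v)=e^{2|v|}\mu(v).$$

**Lemma 3.1.** *Let $E$ be $\kappa$-admissible. Each trajectory can be declared resonant, with $q=b^{-1}$, or nonresonant, with $q=b^{-1-\kappa}$, so that the following hold.*

1. *The velocity varies by $O(q)$, and $x-sv$ varies by $O(1)$. On an interval where $|p|\ge r$, the velocity varies by $O(1/r)$, and by $O(r^{-1-\kappa})$ if $r\gg b$. On resonant trajectories $\mu(v)\lesssim b^{2\delta-1}$.*
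2. *If $y''=\nabla E(p(s))\,y$, then $H(s)=|y-sy'|+\varrho|y'|$ satisfies $H(s)\lesssim H(t)$ for $-Cb\le s\le t$.*
3. *Along the trajectory, $|f|+|\nabla_xf|\lesssim q\bar\mu$ and $|\nabla_vf|\lesssim q\varrho\bar\mu$.*

In particular, $b$ is comparable to $T_0$ plus the distance from any tangent line to the origin.

*Proof.* Divide the trajectory into time steps $I$ of length $(T_0+|p|)/(C\langle v\rangle)$. Call a step resonant if its initial tangent segment passes within distance $1$ of a point of some $\operatorname{supp}W_S$ at which $|(1,v)\cdot\nabla\phi|\le S^{-1/3}$.

Let $k_I$ bound the integrals of $E,\nabla E,\nabla^2E$ over subintervals of $I$, along translates of this segment by at most $1$. At scale $S$ we have $k_I\lesssim S^{-1}(\log S)^{-1/2}$ on resonant steps and $k_I\lesssim S^{-1-\kappa}$ on the others.

Write $Q(s,y)=\int^sE(s',x_0+s'v+y)\,ds'$. Along a curve $y(s)$ the field equals $\frac d{ds}Q(s,y(s))-y'\cdot\nabla_yQ$. Hence

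$$\Big|\int_Ia(s)E(s,x_0+sv+y(s))\,ds\Big|\lesssim k_I(\|a\|_\infty+\|a'\|_1)(1+\|y'\|_1), \tag{3.1}$$

and likewise for $\nabla E$. By continuity, the velocity varies by $O(k_I)$ during the step.

As long as the total variation in velocity stays below $1/10$, each scale occurs in $O(1)$ steps. Resonant steps occur only when a fast trajectory crosses the cone, so there are $O(1)$ of them, all at scales $S\approx b$. Thus $\sum k_I\lesssim q$ and $\sum Sk_I\lesssim1$, which closes the continuity argument. At resonance $|v|\ge(\omega-S^{-1/3})/|\xi|$ and $\gamma(\xi)\le S^{2\delta-1}$. This proves (1).

Write $y=\alpha+s\beta$ with $\beta=y'$. Then $\beta'=\nabla E\,y$ and $\alpha'=-s\nabla E\,y$. By (3.1), during one step
$$|\Delta\alpha|+\varrho|\Delta\beta|\lesssim\varrho k_I(|\alpha|+\varrho|\beta|).$$
Since $\sum\varrho k_I\lesssim1$, and $\varrho$ is increasing for $s\ge0$ and comparable to $b$ for $|s|\lesssim b$, we get (2). If $(\alpha,\beta)=(\alpha_-,0)$ in the far past, the same inequalities give $|\alpha-\alpha_-|+\varrho|\beta|\lesssim q\varrho|\alpha_-|$.

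Finally,
$$F=\mu(v(-\infty))+1_{t\ge T_0}f_0(x(T_0),v(T_0)).$$
Away from $t=T_0$, the vector $G=\nabla_vF$ along the trajectory satisfies $G'=-\nabla_xF$ and $G''=(\nabla E)^TG$. The preceding bound gives (3) for the first term. For the second term use $\varepsilon\langle x(T_0)\rangle^{-N}\lesssim b^{-2}$. ∎

## 4. The Lipschitz estimate

Fix a scale $T$ and put $V=100\sqrt{\log T}$. For $|v|\le2V$, powers of $V$ and the ratio $\bar\mu/\mu$ are $\preceq1$.

For $z=(x_0,v)$ let $\mathcal R_Ju(z)=\int_Ju(s,x_0+sv)\,ds$. Let $[u]_{I,B}$ be the supremum, over intervals $J\subset I$, of the $L^2$ norm of $\mathcal R_Ju$ on $\{|x_0|\le B,\ |v|\le2V\}$. We write $[u]^\mu_{I,B}$ when the measure is $\mu\,dz$. Let $u=\sum_{\Lambda\ge1}u_\Lambda$ be the inhomogeneous Littlewood–Paley decomposition in $x$.

**Lemma 4.1.** *Let $S\le T^2$, let $u$ be supported in $\Omega_S$ with $\|u\|_{X_S}\le1$, and let $B\ge1$, $\vartheta=\min(1,B/S)$. If $I$ ranges over disjoint intervals of equal length, then*

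$$\sum_I[u_\Lambda]_{I,B}^2\preceq\vartheta^2\Lambda^{-2}\ \ (\Lambda>1),\qquad\sum_I[u_1]_{I,B}^2\preceq\vartheta^2S,\qquad[u_1]_{I,B}^\mu\preceq\vartheta .$$

*For the part of $u$ with $|k|\le1/(10V)$, the last bound holds without the weight $\mu$.*

*Proof.* Suppose $B\ll S/V$. For larger $B$, drop the restriction on $x_0$ and use Plancherel's theorem in $x_0$ in the same argument. The lines in question meet $\Omega_S$ only at times $|s|\gtrsim S/V$. Up to Schwartz tails we may restrict to those times.

Let $w$ have spatial frequency $|k|\approx\lambda\ge1/S$. Majorize the indicator of the set of lines by $\Psi(x_0/B)\Psi(v/V)$, with $\hat\Psi$ compactly supported. In the variables $(s,k)$, the quadratic form $\|\mathcal R_Jw\|^2$ then has kernel
$$B^3V^3\,\hat\Psi(B(k-k'))\,\hat\Psi(V(sk-s'k')).$$
For fixed $(s,k)$, its support has $|s-s'|\lesssim S/(B\lambda)$ and $|k'-sk/s'|\lesssim1/S$. Schur's test gives

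$$\|\mathcal R_Jw\|^2\preceq\vartheta^2\lambda^{-1}\|w\|^2_{L^2(J\times\mathbb R^3)}. \tag{4.1}$$

Next, for fixed $(s,x)$ the velocity lies in a ball of radius $O(V\vartheta)$. So for every $w$,

$$\|\mathcal R_Jw\|^2\preceq\vartheta^3|J|\,\|w\|^2_{L^2(J\times\mathbb R^3)}. \tag{4.2}$$

Estimate (4.1) proves the first assertion.

For the third, restrict $v$ to a shell $v_0\le|v|\le v_0+1/V$ and split $\tilde u_1$ into three parts.

* On $|\zeta|\le V^2/S$, use (4.2) and $M_S\gtrsim S/V^2$.
* On the remaining part of $|\tau|\le(v_0+2/V)|k|$ we have $\mu(v)/|k|\preceq M_S$. On $\mathcal B$ this holds because $\omega/|\xi|\le v_0+2/V$ forces $\gamma(\xi)\gtrsim\mu(v)$. Use (4.1).
* On the rest, $|\tau+k\cdot v|\gtrsim|\zeta|/V^3$. This part equals $(\partial_t+v\cdot\nabla_x)w$, where $\tilde w$ is obtained by dividing by $i(\tau+k\cdot v)$. Since $\int|\zeta|^{-2}M_S^{-1}d\tau\preceq1$ on this set, $\sup_t\|\partial_v^\alpha w\|_{L^2_x}\preceq1$. The ray transform is a difference of two values of $w$. Sobolev embedding in $v$ and the volume bound used for (4.2) give $\preceq\vartheta^{3/2}$.

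The weight $\mu$ was used only on $\mathcal B\cap\{|k|\ge1/(10V)\}$, which proves the last assertion. On that set the second assertion follows from (4.1) and $\|u\|_2^2\lesssim S$. Off that set it follows by counting intervals if $|I|\ge1$, and from (4.2) if $|I|\le1$. ∎

We need two extensions. For a function $a(s,z)$ let
$$|a|_I=\sup_z\big(\|a\|_{L^\infty(I)}+|I|^{1/2}\|\partial_sa\|_{L^2(I)}\big).$$

**(R1)** *The bounds of Lemma 4.1 hold for $\int_Ia\,u_\Lambda(s,x_0+sv+y(s,z))\,ds$, with the additional factor $|a|_I(1+\Lambda|y|_I)^C$. The difference between two displacements $y_1,y_2$ gains a factor $\Lambda|y_1-y_2|_I$.*

For $y=0$, integrate by parts against the primitive of $u_\Lambda$ and use Cauchy–Schwarz in $s$. In general write
$$u_\Lambda(s,x+y)=\int u_\Lambda(s,x+y')\Lambda^3K(\Lambda(y-y'))\,dy'$$
with $K$ Schwartz, and absorb $K$ into $a$. The translation by $y'$ replaces $B$ by $B+|y'|$.

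**(R2)** *On intervals of length $L$, the same bounds hold along the trajectories of an admissible field, with Liouville measure and the factor $|a|_I(1+\Lambda L/S)^{1/2}$.*

Indeed, subdivide into intervals of length at most $S/(CV\Lambda)$. On each, label trajectories by a tangent line. The relabelling preserves measure and changes $x_0$ by $O(1)$, and $\Lambda|y|\lesssim1$ by Lemma 3.1. Apply (R1) and Cauchy–Schwarz.

**Proposition 4.2.** *There is an absolute $\theta>0$ such that, for $\kappa$-admissible $E,E'$,*

$$\|\chi_T^h(\mathcal N(E)-\mathcal N(E'))\|_{Y_T}\lesssim T^{-\theta\kappa}\sum_S\min\Big(\frac ST,\frac TS\Big)^{1/2}\|E_S-E_S'\|_{X_S^\flat}.$$

*The same holds with $L^2$ in place of $Y_T$ and $T^C$ in place of $T^{-\theta\kappa}$.*

*Proof.* By convexity it suffices to bound the derivative of $\mathcal N$ at an admissible $E$, in a direction $Z$ supported in $\Omega_S$ with $\|Z\|_{X_S}\le1$. All time intervals below are split at $T_0$, so neither a factor $1_{t\ge T_0}$ nor the jump of $G$ matters.

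The variation of $f$ is $-\int^tZ(p(s))\cdot G(s)\,ds$. Lemma 3.1 and Liouville's theorem give the $L^2$ assertion. By Gaussian decay they also dispose of velocities $|v|\ge V$, and of scales $S\gg TV$, which influence $\Omega_T$ only through velocities $\gtrsim\min(S/T,\log S)$. The terms quadratic in $E$ contribute $O(T^{1/2}T^{-3/2}T^{1/2})$.

By duality we must bound $\mathfrak B=\mathfrak B^\sharp-\mathfrak B^0$, where

$$\mathfrak B^\sharp=\int dz\iint_{s<t}\psi(p(t))\,\chi(v(t))\,Z(p(s))\cdot G(s)\,ds\,dt,$$

and $\mathfrak B^0$ is the same expression with straight lines and $G=\nabla\mu$. Here $\psi$ is supported in $\Omega_T$, $\|\psi\|_{X_T}\le1$, and $\chi$ is a monomial times a smooth cutoff to $|v|\le V+1$.

Put $e_i=\kappa A^{i-7}$ for $1\le i\le6$, with $A$ a large absolute constant. Then $Ce_i\ll e_{i+1}$ and $Ce_6\ll\kappa$.

**Step 1: $S\le T^{1-e_1}$.** A contributing trajectory meets $\Omega_T$ at times $t\gtrsim T/V\gg S$, so the constraint $s<t$ is automatic. On the shell $\langle x_0\rangle\approx B\lesssim SV$, the coefficient norm of $G/\mu$ is $\preceq1+S/B$. By (R2), both forms are

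$$\preceq\sum_B(1+S/B)\min(1,B/S)\,B/T\preceq S/T,$$

which suffices. From now on $T^{1-e_1}\le S\lesssim TV$, and we prove $|\mathfrak B|\lesssim T^{-e_1}$.

**Step 2: Whitney decomposition.** Decompose $\{s<t\}$ into dyadic squares $\{t\in I,\ s\in J\}$ of side $L\le T^{1-3e_1}$, with $L\le\operatorname{dist}(I,J)\le T^{Ce_1}L$. Let $\mathfrak B_L$ be the contribution of the squares of side $L$, with $\psi,Z$ replaced by $\psi_{\Lambda_1},Z_{\Lambda_2}$. Put $\Lambda=\max\Lambda_i$ and

$$m_L(1)=(T/\langle L\rangle)^{1/2},\qquad m_L(\Lambda)=\Lambda^{-1}\ \ (\Lambda>1),\qquad Q=\sum_{B\lesssim TV}q_B\,(B/T)^2.$$

Here $q_B\preceq1/B$ is the supremum of $q$ over contributing trajectories with $\langle x_0\rangle\approx B$. Thus $Q\preceq1/T$. Estimating the two forms separately by (R2) gives

$$|\mathfrak B_L|\lesssim T^{Ce_1}\prod_{i=1,2}(1+\Lambda_iL/T)^{1/2}m_L(\Lambda_i). \tag{4.3}$$

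We claim also that

$$|\mathfrak B_L|\lesssim T^{Ce_1}Q\,(1+\Lambda L)(1+\Lambda L/T)^C\,m_L(\Lambda_1)\,m_L(\Lambda_2). \tag{4.4}$$

For each square, label both flows by $(x,v)$ at a time $s_0\in J$. A trajectory meeting both supports has $|p|\gtrsim T^{1-2e_1}$ on the convex hull of $I\cup J$. Up to factors $T^{Ce_1}$, Lemma 3.1 gives the following coefficient norms:

$$|y|\lesssim L\min(q,1/T),\qquad|\chi(v(t))-\chi(v)|\lesssim LT^{-3/2},$$
$$|G|\lesssim\mu(1+qT),\qquad|G-G(s_0)|\lesssim\mu Lq.$$

Here $y$ is the displacement from the tangent line. Since $q\gtrsim T^{-5/4}$, (R1) allows us to replace the trajectory by that line, $\chi(v(t))$ by $\chi(v)$, and $G$ by $G(s_0)$. The errors have relative size $q\Lambda L$.

After subtracting $\mathfrak B^0$ there remains

$$\iint\nabla_vf(s_0,x,v)\cdot\mathcal R_JZ_{\Lambda_2}\;\chi\;\mathcal R_I\psi_{\Lambda_1}\,dx\,dv .$$

Integrate by parts in $v$ at fixed $x$. The derivative costs $1+\Lambda L$, and $|f|\preceq q\mu$. Decomposing into shells $B$ and summing over squares by Lemma 4.1 proves (4.4).

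Sides $L\le(T\Lambda)^{-C}$ can be discarded by Cauchy–Schwarz, so sums in $L$ cost only logarithms.

**Step 3: high frequencies.** Use (4.4) for $L\le T/\Lambda$ and (4.3) otherwise. For $\Lambda>1$ both give $T^{Ce_1}\Lambda^{-1/2}$. We may therefore assume $\Lambda\le T^{e_2}$.

**Step 4: reduction to separated resonant interactions.** Let $\mathsf w=T^{2e_3-1}$. Split $\chi$ smoothly into parts supported in $\{\mu\ge\mathsf w\}$ and in $\{\mu\le2\mathsf w\}$.

For the first part, trajectories with $B\ge T^{1-e_3}$ are nonresonant. So $Q\preceq T^{-1-e_3}$, and (4.4) gives $T^{Ce_2-e_3}$.

For the second part, the unweighted square sums of Lemma 4.1 allow us to replace $m_L(\Lambda_1)m_L(\Lambda_2)$ in (4.4) by $\mathsf wT$. Thus the sides $L\le T^{1-e_4}$ contribute $T^{Ce_3-e_4}$. Only $T^{Ce_4}$ squares remain. On them, trajectories with $|x_0|\lesssim T^{1-e_5}$ contribute $T^{Ce_4-e_5}$ to either form, as in Step 1. We remove these by a smooth cutoff.

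**Step 5: approximation by a broken line.** Fix one remaining square. Let $z=(x_0,v)$ be the incoming line of a trajectory, and let $z^+$ be its tangent line at time $TV^2$. The map $z\mapsto z^+$ preserves measure.

By stationary phase, the integrals $K_j(z)$ of $\sum_S\nabla^jW_S$ along the line $z$, for $j=0,1$, have the form

$$K_j(z)=T^{-1}\operatorname{Re}\big(e^{i\Theta(z)}\alpha_j(z)\big)$$

up to negligible errors. The amplitudes $\alpha_j$ are supported on lines with $p_*\in\Gamma_{a_0}$. They, and each derivative in $(x_0/T,v)$, cost a factor at most $T^{C(e_5+c)}$.

Outside the window $|s-s_*|\le T^{3/4}$, all integrals of the field and its derivatives along the trajectory are $O(T^{Ce_5-1-\kappa})$. Inside the window they are $O(T^{Ce_5-1})$, and the trajectory is within $O(T^{Ce_5-\kappa})$ of both $z$ and $z^+$. Using (3.1) and integrating twice, we get

$$x(s)\simeq x_0+sv+(s-s_*)_+K_0(z),\qquad G(s)\simeq\big(I+(s-s_*)_+K_1(z)^T\big)\nabla\mu(v).$$

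The errors are $O(T^{Ce_5-\kappa})$ in coefficient norm, after division by $\mu$ in the second formula. The window contributes $O(T^{Ce_5-1/8})$ to this norm. The same formulas hold in terms of $z^+$, with $(s_*-s)_+$ in the first one.

Let $\ell=T^{1-e_6}$. Choose a smooth cutoff $\beta(s,z)$ supported where $p_*\in\Gamma_{3a_0}$ and $s\ge s_*-2\ell$, and equal to $1$ where $p_*\in\Gamma_{2a_0}$ and $s\ge s_*-\ell$. Use the label $z$ in the part $1-\beta$ of $\mathfrak B^\sharp$, and the label $z^+$ in the part $\beta$.

In the second part, drop the displacement, which is now $O(T^{Ce_5}\ell/T)$. In both parts, replace $r_+$ by a smooth function that vanishes for $r\le\ell$ and equals $r$ for $r\ge2\ell$. By (R1) the total error is
$$\lesssim T^{Ce_5}\big(T^{-e_6/2}+T^{e_6-\kappa}\big).$$

Now remove the displacement from $\psi$ by the reproducing formula in (R1), and expand in Fourier series in $\Theta$. Up to a factor $T^{C(e_6+c)}$ and a spatial translation of $\psi$, we are left with forms

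$$\mathsf w\int dz\int_I\int_Je^{in\Theta(z)}a_n(z,s,t)\,\psi(t,x_0+tv)\,Z(s,x_0+sv)\,ds\,dt. \tag{4.5}$$

The amplitudes $a_n$ are bounded, and each derivative in $(x_0/T,v,s/T,t/T)$ costs $T^{C(e_6+c)}$. By construction, if $n\ne0$ then $|s-s_*|\ge\ell$ and $|t-s_*|\ge\ell$ on the support of $a_n$. The form $\mathfrak B^0$ is of type (4.5) with $n=0$.

**Step 6: oscillation.** Use as variables the two points $p=(t,x_0+tv)$ and $p'=(s,x_0+sv)$. Then $dz\,ds\,dt=|t-s|^{-3}dp\,dp'$.

If $n=0$, the kernel is smooth on the scale $T^{1-C(e_6+c)}$. So only spatial frequencies $|k|\le T^{-1/2}$ contribute. The unweighted bound of Lemma 4.1, after integration by parts in $s$ and $t$, gives $\mathsf wT^{C(e_6+c)}$.

If $n\ne0$, we claim that the $4\times4$ matrix $\partial_p\partial_{p'}\Theta$ is invertible. Write
$$\mathbf e=p-p',\qquad p_*=p'+\lambda\mathbf e,\qquad g=\nabla\phi(p_*),\qquad H=\nabla^2\phi(p_*).$$
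Then $g\cdot\mathbf e=0$ and $\nabla_p\Theta=\lambda g$. A variation $\dot p'$ at fixed $p$ gives

$$\dot p_*=(1-\lambda)\dot p'+\dot\lambda\mathbf e,\qquad H\mathbf e\cdot\dot p_*=g\cdot\dot p',\qquad(\nabla_p\Theta)^{\boldsymbol\cdot}=\dot\lambda g+\lambda H\dot p_* .$$

By homogeneity and convexity, $\ker H=\mathbb Rp_*$ and $g\cdot p_*=\phi(p_*)\ne0$. Pairing the last identity with $p_*$ determines $\dot\lambda$. It then determines $H\dot p_*$, hence both $H\dot p'$ and $g\cdot\dot p'$, and hence $\dot p'$.

Since $|\lambda|,|1-\lambda|\ge T^{-Ce_6}$, the inverse is bounded by $T^{Ce_6}$ after rescaling $p,p'$ by $T$.

Hörmander's theorem [7] says that an oscillatory integral operator on $\mathbb R^4$ with frequency $\Lambda_0$ and nondegenerate mixed Hessian has $L^2$ norm $O(\Lambda_0^{-2})$. The constant is polynomial in the inverse Hessian and in finitely many derivatives of the phase and amplitude. Here $\Lambda_0=|n|T$, so (4.5) is at most

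$$\mathsf wT^{C(e_6+c)}\,T^{-3}T^4T^{-2}\|\psi\|_2\|Z\|_2\lesssim\mathsf wT^{C(e_6+c)}.$$

In both cases the bound is $O(T^{-1/2})$. The proposition follows with $\theta=A^{-6}/3$. ∎

## 5. The linear problem

### 5.1 The space of sources

For $R\ge S^c$ we define a smoothing operator $\Pi_{S,R}$ on the Fourier side. If $R\ge S$, it is multiplication by $\eta(k/R^\delta)$. If $R<S$, put

$$\widetilde{\Pi_{S,R}u}=\eta_0\tilde u+(1-\eta_0)\,\eta(\zeta/R^\delta)\,\varkappa\,\eta(D_\xi/R)(\varkappa\tilde u),\qquad\eta_0=\eta(S^{1-\delta}\zeta/R).$$

Here $\eta(D_\xi/R)$ is convolution in $\xi$ at fixed $\nu$. The cutoff $\varkappa(\xi)$ equals $1$ for $|\xi|\le a(S,R)-\delta$ and vanishes for $|\xi|\ge a(S,R)$, where

$$a(S,R)=a_0\Big(1+\frac{\log R}{\log S}\Big).$$

The weight $M_S$ varies by a bounded factor over $\xi$-distances $S^{-c/2}$, so these operators are uniformly bounded on $Y_S$. For $R<S$, the function $\widetilde{\Pi_{S,R}\chi_S^hu}$ has cost $RS^\delta$ in $\xi$.

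Let $\mathcal K$ be the set of real $\Sigma$ supported in $t\ge T_0$ such that, for all $S$, all $0\le h\le1/S$ and all $R\ge S^c$,

$$\|\chi_S^h\Sigma\|_{Y_S}\le S^{-c\sigma},\qquad\|(1-\Pi_{S,R})\chi_S^h\Sigma\|_{Y_S}\le R^{-\sigma}. \tag{5.1}$$

It is complete for the metric $\mathrm d(\Sigma,\Sigma')=\sum_SS^\delta\|\chi_S(\Sigma-\Sigma')\|_{Y_S}$. The fixed data terms $\Sigma^0,Q^0$ satisfy (5.1), and we treat them as components of $\Sigma$ in this section.

**Lemma 5.1.** *If $u=\chi_S^h\Sigma$ or $u=\Pi_{S,R}\chi_S^h\Sigma$ with $\Sigma\in\mathcal K$, then*

$$\int_{|\nu|\le4S^\delta}\ \sup_{|\xi|\le a_0/2}M_S^{-1}\big(|\tilde u|^2+1_{\mathcal B}S^{-2}|\partial_\nu\tilde u|^2\big)\,|\nu|^3d\nu\lesssim S^{-2\kappa_0}.$$

*Proof.* Telescope dyadically in $S^c\le R<S$. The piece at level $R$ has norm $O(R^{-\sigma})$ and cost $RS^\delta$ in $\xi$. This includes the final remainder, at level $S$. Bernstein's inequality in $\xi$ gives $\sum_R(RS^{2\delta})^{3/2}R^{-7/4}\lesssim S^{-\kappa_0}$. ∎

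### 5.2 Dispersion

Fix $T$. Call $w$ an *$R$-profile* if $\tilde w$ is supported in $|\zeta|\le2R^\delta$ and, in the region $|\zeta|\ge RT^{C\delta-1}$, is supported in $|\xi|\le a(T,R)+C\delta$ and has cost $RT^{C\delta}$ in $\xi$.

Call a function $u$ on $\Omega_T$ *$R$-regular* if it has the following property. Let $P(r)$ be any smooth family of points with $|\partial_r^\alpha P|\preceq T$. Suppose that either $\phi\circ P$ is constant, or $P$ stays outside $\Gamma_{a(T,R)+C\delta}$. Then $u(P(r)+y)$, for $y\in\mathbb R^4$ with $|y|\lesssim1$, has cost $RT^{C\delta}$ in $r$ and cost $R^\delta$ in $y$.

**Lemma 5.2.** *Let $T\le T'\le T^C$. Every $w$ satisfies*

$$\|\chi_T^hw\|_\infty+T^{-1/2}\operatorname{kick}(\chi_T^hw)\preceq\|\langle\nabla_x\rangle^2w\|_{X_{T'}}. \tag{5.2}$$

*If $T^c\le R\le T$ and $w$ is an $R$-profile with $\|w\|_{X_{T'}}\le B\le T^C$, then $\chi_T^hw$ is $R$-regular. Up to negligible errors, for $|\beta|\le4$,*

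$$T^{3/2}\|\partial_x^\beta(\chi_T^hw)\|_\infty+T\operatorname{kick}(\partial_x^\beta(\chi_T^hw))\lesssim T^{C\delta}R^{3/2}B. \tag{5.3}$$

*Proof.* A line integral is $\preceq\int\min(T,|\tau+k\cdot v|^{-1})|\tilde w|\,d\zeta$. Apply Cauchy–Schwarz. Off $\mathcal B$ we have $M_{T'}\gtrsim1$. On $\mathcal B$, slow lines have $|\tau+k\cdot v|\gtrsim1$. For fast lines, $\tau+k\cdot v$ and $\tau\pm\omega(k)$ are independent coordinates with Jacobian $\gtrsim1$. Their integrals give $T$ and $\log T'$ respectively. The supremum is estimated in the same way. This proves (5.2).

For a profile, split at $|\zeta|\approx\lambda_0=RT^{C'\delta-1}$, with $C'$ large. The low part is clearly $R$-regular. If $\lambda_0\ll1$, Bernstein's inequality bounds its supremum by $\lambda_0^2B$ and its kick by $T^{1/2}\lambda_0^{3/2}B$, up to logarithms. Otherwise use (5.2).

Expand the high part in Fourier series $\sum_{n\in\mathbb Z^3}c_n(\nu)e^{in\cdot\xi}$, multiplied by a cutoff in $\xi$. Only $|n|\le RT^{C\delta}$ matter, and then $|n/\nu|\le T^{1-\delta}$. Cauchy–Schwarz and (2.2) give

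$$\sum_n\int_{|\nu|\approx\lambda}|c_n|\,d\nu\lesssim T^{C\delta}R^{3/2}\lambda^{-1}B.$$

By stationary phase in $\xi$, the coefficient $c_n(\nu)$ multiplies, on $\Omega_T$, the function

$$|\nu|^3(|\nu|T)^{-3/2}e^{i\nu\phi(p_n)}A_\nu(p_n/T),\qquad p_n=(t,x+n/\nu),$$

up to rapidly decreasing errors. The $A_\nu$ are uniformly smooth and supported in $\Gamma_{a(T,R)+C\delta}$.

By (2.3) and van der Corput's lemma, integration along a line contributes a factor at most $(T/\lambda)^{1/2}$. This gives (5.3). If $\phi\circ P$ is constant, all $r$-derivatives of $\nu\phi(P+y+(0,n/\nu))$ are $\preceq|n|+|\nu|$. This gives regularity. ∎

### 5.3 The field of a source

**Proposition 5.3.** *Let $\Sigma\in\mathcal K$ and $E_T=\chi_T\mathcal E(\Sigma)$. There are fields $W_T$ and $E_T^R$, for $R\ge2$, with the following properties.*

1. *The fields $\sum E_T$ and $E^R=\sum E_T^R$ are $\kappa_0$-admissible, with the same waves $W_T$. Moreover $|A_T|\lesssim T_0^{-\kappa_0}(\log T)^{-1/2}$.*
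2. *We have*
$$\|W_T\|_{X_T}\preceq1,\qquad\|E_T-W_T\|_{X_T^\flat}\lesssim T^{C\delta-c\sigma},\qquad\|E_T-E_T^R\|_{X_T^\flat}\lesssim T^{C\delta}R^{-\sigma}\log^CR.$$
3. *If $T^c\le R\le T^{1-4\delta}$, then $E_T^R$ is $R$-regular. For larger $R$, it is a spatial mollification of $E_T$ at length $R^{-\delta}$.*
4. *$\|\chi_T(\mathcal E(\Sigma)-\mathcal E(\Sigma'))\|_{X_T}\lesssim T^\delta\,\mathrm d(\Sigma,\Sigma')$.*

*Proof.* The term $\chi_TE^0$ satisfies (A2). It has $X_T^\flat$ norm $O(T^{-2})$, together with $N/4-2$ spatial derivatives. We omit it from $E_T^R$ when $R\le T^{1-4\delta}$.

The other terms have the form

$$\chi_Te^{ht}\,\mathfrak m_hu_S,\qquad h=\frac1{\max(S,T)},\qquad\mathfrak m_h=\mathfrak m(\tau-ih,k),\qquad u_S=\chi_S^h\Sigma .$$

Lemma 5.2 applies equally with the cutoff $\chi_Te^{ht}$.

**Step 1: multiplier bounds.** By (2.2), $\mathfrak m_h$ maps $Y_S$ to $X_{1/h}$ with norm $O(\log T)$. More precisely, the estimate holds with the bounded weight

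$$\mathfrak w=\frac{|k|}{\langle k\rangle\min(1,|\zeta|+h)^{1/2}\min(1,|\zeta|+1/S)^{1/2}}$$

inserted in the $Y_S$ integral, and it can be restricted to any cone. This is a pointwise statement, except on $\mathcal B$ when $S<T$. There it follows, for each $\xi$, from the Sobolev inequality on $\nu$-intervals of length $1/S$:

$$\int\frac{|\tilde u|^2\,d\nu}{||\nu|-1|+\gamma+1/T}\lesssim\log T\int\frac{|\tilde u|^2+S^{-2}|\partial_\nu\tilde u|^2}{||\nu|-1|+\gamma+1/S}\,d\nu .$$

Multiplication by $\chi_Te^{ht}$ maps $X_{1/h}$ to $X_T$ with norm $O(\log^C(1/h))$. Indeed, $M_T\lesssim M_{1/h}$ except on $\mathcal B\cap\{||\nu|-1|\le1/T\}$, and that part is bounded in $L_t^\infty L_x^2$ by Cauchy–Schwarz. This proves (4).

On the region $|\xi|\lesssim1/R$, $|\nu|\le4S^\delta$ we have $\mathfrak w\lesssim S^\delta/R$. By Lemma 5.1, the contribution of this *small cone* is

$$\preceq R^{-5/2}S^{-\kappa_0/2}. \tag{5.4}$$

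**Step 2: $R>T^{1-4\delta}$.** By (5.1) and Step 1, the part of $E_T$ at spatial frequencies $\gtrsim R^\delta$ has norm $\preceq R^{-\sigma}\log^CR$, for every $R\ge2$. Define $E_T^R$ using a compactly supported mollifier whose moments of orders $1$ to $3/\delta$ vanish. This gives (2) and (3) in this range.

**Step 3: $T^c\le R\le T^{1-4\delta}$.** Call a source *late* if $S>T^{1-3\delta}$. We discard a late source if $S^c>R$. Otherwise we retain

$$(1-\eta(R\xi))\,\mathfrak m_h\Pi_{S,R}u_S. \tag{5.5}$$

By (2.1), $\mathfrak m_h$ has cost $R$ in $\xi$ for $|\xi|\ge1/R$. So (5.5) is an $R$-profile. The error is controlled by (5.1) and (5.4).

For an *early* source, $S\le T^{1-3\delta}$, put

$$\Xi=\eta\big(T^{1-\delta}(|\nu|-1)\big)\,\eta\big(T^{1-\delta}\gamma(\xi)\big).$$

Each $\zeta$-derivative of $(1-\Xi)(1-\eta(T^{1-\delta}k))\mathfrak m_h$ costs $\preceq T^{1-\delta}$. Since $\Omega_S$ and $\Omega_T$ are at distance $\gtrsim T$, this part is negligible. From the rest we retain the two $R$-profiles

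$$\Xi\,(1-\eta(R\xi))\,\mathfrak m_h\Pi_{S,R}u_S,\qquad\eta(T^{1-\delta}k)\,\eta(T^{1-\delta}\zeta/R)\,\mathfrak m_hu_S. \tag{5.6}$$

The discarded terms are covered by (5.1) and (5.4), except in the region $|k|\lesssim T^{\delta-1}$, $|\nu|\ge4S^\delta$. There the source has norm $O(S^{-\sigma})$. As it is supported in $|x|\lesssim S$, Bernstein's inequality in $k$ bounds its contribution by $T^{\delta-1}(ST^{\delta-1})^{3/2}S^{-\sigma}$.

Let $E_T^R$ be the sum of the retained terms, each multiplied by $\chi_Te^{ht}$. It satisfies (2), and it satisfies (3) by Lemma 5.2.

**Step 4: the main wave.** Take $R=T^c$. The terms (5.5) have total norm $O(T^{C\delta-c\sigma})$. So do the second terms in (5.6), since $\mathfrak w\lesssim T^\delta(S/T)^{1/2}$ on their support.

Consider the sum of the first terms in (5.6). On $\operatorname{supp}\Xi$ we have $M_S\approx1/S$. By Lemma 5.1 and the Sobolev inequality in $\nu$, the function $\widetilde{\Pi_{S,R}u_S}$ is $O(S^{-\kappa_0})$ there. It differs from its value at $\nu=\pm1$ by $O(S^{-\kappa_0}T^{-\delta})$. By (2.1),

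$$\mathfrak m_h=\frac{m_\pm(\xi)}{\nu\mp1-z_\pm(\xi)}+O(T^{2\delta}),\qquad|m_\pm|\lesssim|\xi|\lesssim(\log T)^{-1/2},\qquad|\operatorname{Im}z_\pm|\gtrsim\frac1T .$$

The Fourier transform of $(\nu-z)^{-1}$ times a dilate of $\eta$ is bounded, uniformly in $z$ and in the dilation.

Apply stationary phase in $\xi$, where the amplitude has cost $T^{c+C\delta}\ll T^{1/2}$, and then integrate in $\nu$. Up to a negligible error we obtain a field $W_T$ satisfying (A1), with the amplitude bound in (1). The first two bounds in (2) follow. For $R<T^c$ we set $E_T^R=W_T$.

**Step 5: admissibility.** Telescope $E_T-W_T$ through the fields $E_T^R$, with dyadic $R$ between $T^c$ and $T^{1-4\delta}$. The term at level $R$ consists of profiles of total norm $O(T^{C\delta}R^{-\sigma})$. Since
$$\sum_{R\ge T^c}T^{C\delta}R^{-1/4}\lesssim T^{-\kappa_0},$$
(5.3) gives (A2) for these terms.

The final remainder has norm $O(T^{C\delta-7/4})$. By Step 2 this remains true with six spatial derivatives. So (5.2) gives (A2) for it too.

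Partial sums and spatial mollifications obey the same bounds, and mollification changes $W_T$ by $O(R^{-3})$. ∎

## 6. The nonlinearity preserves regularity

**Proposition 6.1.** *There is $C_1$, independent of $\delta$, such that the following holds. Let $\Sigma\in\mathcal K$, and suppose that*
$$R:=T^{-C_1\delta}(R')^{1-\delta^3}\ge T^{c+\delta}.$$
*Then*

$$\|(1-\Pi_{T,R'})\chi_T^h\,\mathcal N(E^R)\|_{Y_T}\lesssim(TR')^{-10}.$$

*Proof.* In this proof, $\preceq$, cost and negligibility refer to powers of $TR'$. Put $\Lambda=R^\delta$ and $V=100\sqrt{\log(TR')}$. We may cut off the velocity integrals smoothly to $|v|\le2V$.

The remaining trajectories meet only scales $S\lesssim TV$. They meet no field before time $-Cb$. Indeed, a piece $E_S^R$ not supported in $t\ge T_0$ has $\log S\gg V$ and is supported in $t\ge-2S/\log S$.

The terms quadratic in $E^R$ have all the regularity established below, by Proposition 5.3(3). The argument for $f^{lin}$ is the one for $F$, with the displacement set to zero. We therefore consider a moment of $F$.

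**Step 1: differentiating trajectories.** Consider a family of endpoints $(p(r),v(r))$, for $r$ near $0$. Parametrize the line through each endpoint by $P(\varsigma,r)$, for $\varsigma\le t(0)$. We require that its time component $s(\varsigma,r)$ satisfy $s(\varsigma,0)=\varsigma$, and that $P(t(0),r)=p(r)$.

Let $y,u$ be the deviations in position and velocity of the backward trajectory from this line. With $\mathsf J=\partial_\varsigma s$,

$$\partial_\varsigma y=\mathsf Ju,\qquad\partial_\varsigma u=\mathsf F(\varsigma,y,r):=\mathsf J\,E^R(P(\varsigma,r)+(0,y)),\qquad y=u=0\ \text{ at }\varsigma=t(0).$$

At $r=0$, Lemma 3.1 gives $|y|+\varrho|u|\lesssim1$.

Suppose that $|\partial_r^\alpha\mathsf J|\preceq1$ and $|\partial_r^\alpha P|\preceq T_0+|P|$. Suppose also that $\mathsf F$ has cost $\mathsf R\ge R$ in $r$ and cost $\Lambda$ in $y$. We claim that the $r$-derivatives $y_n,u_n$ of order $n\ge1$, at $r=0$, satisfy

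$$|y_n|+\varrho|u_n|\preceq\mathsf R^n\Lambda^{2n-2}. \tag{6.1}$$

For fixed $(y,r)$, the integral of $\mathsf F$ over part of a step is an integral of $E^R$ along a straight line. It is therefore $O(1/\varrho)$. By interpolation, the corresponding integral of $\partial_r^j\partial_y^m\mathsf F$ is $\preceq\mathsf R^j\Lambda^m/\varrho$. By the proof of (3.1), this remains true along $y(\varsigma)$, and after multiplication by functions of bounded variation.

The pair $(y_n,u_n)$ solves the variational equation with two kinds of forcing:

* the first equation contains terms $(\partial_r^j\mathsf J)u_{n-j}$, with $j\ge1$;
* the second contains terms $(\partial_r^j\partial_y^m\mathsf F)\,y_{n_1}\cdots y_{n_m}$, with $j+\sum n_i=n$ and all $n_i<n$.

By induction, the first terms, and the primitives of the second on each step, are $\preceq\mathsf R^n\Lambda^{2n-2}/\varrho$. Apply Duhamel's formula and Lemma 3.1(2), integrating by parts on each of the logarithmically many steps. This proves (6.1).

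For spatial translations of the endpoint, interpolate from the kick bound for $\nabla E^R$ instead. A derivative of $\mathsf F$ of total order $m\ge1$ then has primitive $\preceq\Lambda^{m-1}/\varrho$. The same induction gives $|y_n|+\varrho|u_n|\preceq\Lambda^{n-1}$.

Thus spatial derivatives of the moment cost $\preceq\Lambda$. Since $(R')^\delta/\Lambda\ge(R')^{\delta^4}$, this proves the proposition when $R'\ge T$.

Assume from now on that $R'<T$. If $T\le T_0^{1/\delta}$, the contribution of $f_0$ is negligible by the choice of $\varepsilon$. Otherwise we may replace $f_0$ by $\eta(x/T^\delta)f_0$. In either case there is no jump on $\Omega_T$. Iterating

$$\partial_t\int\chi F\,dv=-\operatorname{div}\int v\chi F\,dv+E^R\cdot\int\nabla\chi\,F\,dv$$

shows that time derivatives also cost $\preceq\Lambda$. Hence frequencies $|\zeta|\ge(R')^\delta$ are negligible.

**Step 2: families that preserve the phase.** Let $R_1=R^{1/(1-4\delta)}\ll T$ and $a=a(T,R)+C\delta$. Define

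$$\mathcal P=\{|p|\ge100R_1\}\cap\Big(\Gamma_a\cup\big(\Gamma_{3a_0}\cap\{|p|\le T/100\}\big)\Big),\qquad\mathcal P_j=\{\operatorname{dist}(p,\mathcal P)<j\delta|p|\}.$$

By Proposition 5.3(3), $\mathsf F$ has cost $\mathsf R=RT^{C\delta}$ in $r$ if the following two conditions hold:

* $\phi(P(\varsigma,r))$ is independent of $r$ wherever $P(\varsigma,0)\in\mathcal P_1$;
* $s(\varsigma,r)=\varsigma$ wherever $|P(\varsigma,0)|\le10R_1$.

We construct such families about any $p_0\in\operatorname{supp}\chi_T$, in two cases.

* **Case I:** $p_0\in\mathcal P_4$. Let $p(r)$, $r\in\mathbb R^3$, parametrize the level set of $\phi$ through $p_0$ at scale $T$. Put $j=5$.
* **Case II:** $p_0\notin\mathcal P_4$. Let $p(r)=p_0+Tr$, $r\in\mathbb R^4$. Put $j=1$.

First decompose the velocity integral smoothly according to the size of $x_0=x-tv$. Where $|x_0|\gtrsim T/V^2$, use the integration variable $\upsilon=v$. Where $\langle x_0\rangle\approx B\lesssim T/V^2$, we have $t\gtrsim T/V$, and we use $\upsilon=x_0/B$.

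In both situations, the point of the line at a fixed time has $(r,\upsilon)$-derivatives $\preceq T_0+|P|$. Localize $\upsilon$ to balls of radius $T^{-\delta}$.

Suppose that the central line of a ball has a critical point $p_*\in\mathcal P_{j+2}$. We change variables $\upsilon=\upsilon(r,\upsilon')$ so that $\Theta$ is independent of $r$. For the two choices of $\upsilon$ we have, respectively,

$$\nabla_\upsilon\Theta=(s_*-t)\,\xi(p_*),\qquad\nabla_\upsilon\Theta=B(1-s_*/t)\,\xi(p_*).$$

In Case II these have size $\gtrsim TV^{-2}$ and $\gtrsim B/V$, so the implicit function theorem applies.

In Case I the line is fast and meets the cone at scale $T$, so $\upsilon=v$. Here we use the Morse coordinate

$$\mathfrak u=\operatorname{sgn}(t-s_*)\sqrt{(\phi(p)-\Theta)/T}.$$

It is smooth by (2.3). From $2T\mathfrak u\nabla_v\mathfrak u=(t-s_*)\xi(p_*)$ we get $|\nabla_v\mathfrak u|\gtrsim V^{-2}$, even at $t=s_*$. We keep $\mathfrak u$ fixed, and this keeps $\Theta$ fixed because $\phi(p(r))$ is constant.

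All derivatives of these changes of variables are $\preceq1$.

Next, on the part of the line in $\mathcal P_{j+1}$, define $s^\sharp(\varsigma,r)$ by keeping the Morse coordinate along the line fixed. If there is no critical point in $\mathcal P_{j+2}$, then $|\phi'|\gtrsim1$ on $\mathcal P_{j+1}$ by (2.3), and we keep $\phi$ itself fixed. In either situation $\phi$ is preserved, and

$$|\partial_r^\alpha\partial_\varsigma^ms^\sharp|\preceq|P|^{1-m}.$$

Set $s=\varsigma+\beta(\varsigma)(s^\sharp-\varsigma)$, where the cutoff $\beta$ equals $1$ on $\mathcal P_j$ and is supported in $\mathcal P_{j+1}$. In Case I the endpoint condition holds automatically. In Case II we obtain it by adding $t(r)-t(0)$ times a bump of width $\approx T/V$ at the endpoint, supported outside $\mathcal P_2$.

These families satisfy the hypotheses of Step 1. The cutoffs and Jacobians have cost $T^{2\delta}$. On trajectories carrying $f_0$, the time $T_0$ is not moved. By (6.1), the function $u=\chi_T^h\mathcal N(E^R)$ therefore has the following property, up to negligible errors:

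> $u$ has cost $\mathsf R'=RT^{C\delta}$ along the level sets of $\phi$ in $\Gamma_{4a_0}$, and cost $\mathsf R'$ in all the variables $p/T$ outside $\Gamma_{a+C\delta}$.

**Step 3: the Fourier transform.** Split $u$ by an angular cutoff. The exterior part has negligible Fourier transform for $|\zeta|\ge\mathsf R'T^{\delta-1}$.

For the interior part use the coordinates

$$p=\lambda\,\pi(r),\qquad\pi(r)=\frac{(1,\nabla\omega(r))}{\omega(r)-r\cdot\nabla\omega(r)},$$

in which $\phi=-\lambda$. The phase $\zeta\cdot p$ is stationary in $r$ only when $\zeta$ is parallel to $(-\omega(r),r)$. So for $|\zeta|\ge\mathsf R'T^{\delta-1}$, the function $\tilde u$ is negligible outside $|\xi|\le a+C\delta$.

Inside this cone, $\zeta\cdot p=\nu\lambda\Phi(\xi,r)$, where

$$\Phi=-1-\frac{\omega(\xi)-\omega(r)-\nabla\omega(r)\cdot(\xi-r)}{\omega(r)-r\cdot\nabla\omega(r)}.$$

Both gradients of $\Phi$ vanish at $\xi=r$, and $\nabla_r\Phi$ is an invertible smooth matrix times $\xi-r$. Hence
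$$\nabla_\xi e^{-i\zeta\cdot p}=\mathsf A(\xi,r)\nabla_re^{-i\zeta\cdot p}$$
with $\mathsf A$ smooth. Integrating by parts in $r$ shows that $\tilde u$ has cost $\mathsf R'$ in $\xi$.

If $C_1$ is large, then $R'\ge\mathsf R'T^{2\delta}$ and $a(T,R')\ge a+(C+1)\delta$. Thus every cutoff in $\Pi_{T,R'}$ changes $u$ negligibly. The same applies to $pu/T$, which controls the $\partial_\nu$ term in the $Y_T$ norm. ∎

## 7. Proof of the theorem

**The map $\mathcal N\circ\mathcal E$ preserves $\mathcal K$.** Let $\Sigma\in\mathcal K$, $E=\mathcal E(\Sigma)$ and $W=\sum W_S$. Both $E$ and $\mathcal N(E)$ are supported in $t\ge T_0$.

The source $\mathcal N(0)$ consists of moments of the free transport of $f_0$. By duality and Lemma 4.1, $\|\chi_T^h\mathcal N(0)\|_{Y_T}\preceq T^{-1}$.

The fields $0$ and $W$ are $\frac18$-admissible. Apply Proposition 4.2 to the pairs $(W,0)$ and $(E,W)$, and use Proposition 5.3(2). This gives

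$$\|\chi_T^h\mathcal N(E)\|_{Y_T}\lesssim T^{-\theta/9}+T^{C\delta-\theta\kappa_0-c\sigma}\lesssim T^{-c\sigma-\theta\kappa_0/2}. \tag{7.1}$$

For $T_0$ large, this is the first inequality in (5.1).

Now let $R'\ge T^c$, and define $R$ as in Proposition 6.1. If $R<T^{c+\delta}$, then $R'\le T^{c+C\delta}$, and (7.1) also gives the second inequality. Otherwise Proposition 6.1 handles $\mathcal N(E^R)$, and it remains to estimate

$$\Delta=\|(1-\Pi_{T,R'})\chi_T^h(\mathcal N(E)-\mathcal N(E^R))\|_{Y_T}.$$

If $R'\le T^{1/\delta^2}$, Propositions 4.2 and 5.3 give
$$\Delta\lesssim T^{C\delta-\theta\kappa_0}(R')^{-\sigma}.$$

If $R'>T^{1/\delta^2}$, then $1-\Pi_{T,R'}$ maps $L^2$ to $Y_T$ with norm $O((R')^{-\delta/2})$. The $L^2$ form of Proposition 4.2 gives
$$\Delta\lesssim(R')^{-\sigma-\delta/2+C\delta^2}.$$

In both cases $\Delta\le\frac12(R')^{-\sigma}$ for $T_0$ large.

**Contraction.** Propositions 4.2 and 5.3(4) give

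$$\mathrm d\big(\mathcal N\mathcal E(\Sigma),\mathcal N\mathcal E(\Sigma')\big)\lesssim\sum_TT^{2\delta-\theta\kappa_0}\,\mathrm d(\Sigma,\Sigma').$$

For $T_0$ large, there is therefore a fixed point $\Sigma\in\mathcal K$.

**The fixed point solves (1.1).** Let $E=\mathcal E(\Sigma)=\nabla\Delta^{-1}\rho$, and put $\rho_f=\int f\,dv$. We have $\int f^{lin}dv=-(D-1)\rho$, so the discrepancy $\mathfrak d=\rho_f-\rho$ equals $m_0-D\rho$. The moment equations are

$$\partial_tm_0+\operatorname{div}m_1=\delta_{t=T_0}\rho_0,\qquad\partial_tm_1+\operatorname{div}m_2=E\rho_f+\delta_{t=T_0}j_0 .$$

Since $E$ is a gradient, $E\rho=\operatorname{div}(E\otimes E-\frac12|E|^2I)$. Therefore

$$\mathsf L(m_0-\rho^0)=\mathsf P(\Sigma-\Sigma^0)-\operatorname{div}(E\mathfrak d).$$

Comparing with (2.4), we find $\mathsf L\mathfrak d=-\operatorname{div}(E\mathfrak d)$, that is,

$$\mathfrak d(t)=-\int_{T_0}^t(t-s)e^{-(t-s)|\nabla|}\operatorname{div}(E\mathfrak d)(s)\,ds .$$

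The operators $se^{-s|\nabla|}\operatorname{div}$ are uniformly bounded on $L^2$. Also $\mathfrak d\in L^\infty_{loc}L^2$, by admissibility and Duhamel's formula for $f$. Gronwall's lemma gives $\mathfrak d=0$.

On $t\ge T_0$ the field is continuous in time with values in $C_b^2$, so the solution is classical.

**Decay.** Condition (A2) and Proposition 5.3(1) give

$$|E|+|\nabla E|\lesssim T_0^{-\kappa_0}|p|^{-3/2}(\log|p|)^{-1/2}+|p|^{-3/2-\kappa_0}.$$

At time $t$, the waves $W_T$ are supported in $|x|\lesssim t(\log t)^{-1/2}$. Hence

$$\|E(t)\|_2\lesssim T_0^{-\kappa_0}(\log t)^{-5/4}+t^{-\kappa_0}.$$

**Scattering.** Let $t\le t'\le2t$, and consider the trajectory through $(t',x+t'v,v)$.

If $b\gtrsim t$, then both $f(t,x+tv,v)$ and $f(t',x+t'v,v)$ are $O(\bar\mu/t)$, by Lemma 3.1.

If $b\ll t$, then at time $t$ the trajectory differs from $(x+tv,v)$ by $O(t^{-\kappa_0})$ in position and by $O(t^{-1-\kappa_0})$ in velocity. Since $F$ is transported and $|\nabla_xF|+t^{-1}|\nabla_vF|\lesssim\bar\mu$, the two values of $f$ differ by $O(t^{-\kappa_0}\bar\mu)$.

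Summing dyadically gives the limit $f_\infty$. We translate time back and take $T_0$ large in terms of $\varepsilon_1$. This yields all the stated bounds.

**Uniqueness.** Let $(f',E')$ be another solution. The identity $\partial_tE=-\nabla\Delta^{-1}\operatorname{div}\int vf\,dv$ bounds $\|E-E'\|_2$ by the time integral of $\|\langle v\rangle^3(f-f')\|_2$. The difference $f-f'$ is transported by $E'$, with source $(E'-E)\cdot\nabla_vF$, and $|\nabla_vF|\lesssim t\bar\mu$. Gronwall's lemma gives $f=f'$. ∎

## References

1. J. Bedrossian, N. Masmoudi, C. Mouhot, *Landau damping: paraproducts and Gevrey regularity*, Ann. PDE 2 (2016).
2. J. Bedrossian, N. Masmoudi, C. Mouhot, *Landau damping in finite regularity for unconfined systems with screened interactions*, Comm. Pure Appl. Math. 71 (2018).
3. J. Bedrossian, N. Masmoudi, C. Mouhot, *Linearized wave-damping structure of Vlasov–Poisson in $\mathbb R^3$*, arXiv:2007.08580.
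4. R. Glassey, J. Schaeffer, *On time decay rates in Landau damping*, Comm. Partial Differential Equations 20 (1995).
5. D. Han-Kwan, T. T. Nguyen, F. Rousset, *Asymptotic stability of equilibria for screened Vlasov–Poisson systems via pointwise dispersive estimates*, Ann. PDE 7 (2021).
6. D. Han-Kwan, T. T. Nguyen, F. Rousset, *On the linearized Vlasov–Poisson system on the whole space around stable homogeneous equilibria*, Comm. Math. Phys. 387 (2021).
7. L. Hörmander, *Oscillatory integrals and multipliers on $FL^p$*, Ark. Mat. 11 (1973).
8. L. Huang, Q.-H. Nguyen, Y. Xu, *Sharp estimates for screened Vlasov–Poisson system around Penrose-stable equilibria in $\mathbb R^d$, $d\ge3$*, arXiv:2205.10261; and *Nonlinear Landau damping for the 2d Vlasov–Poisson system with massless electrons around Penrose-stable equilibria*, arXiv:2206.11744.
9. A. D. Ionescu, Q.-H. Nguyen, *Nonlinear Landau damping for the unconfined Vlasov–Poisson system in 2D*, arXiv:2609.28251.
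10. A. D. Ionescu, B. Pausader, X. Wang, K. Widmayer, *Nonlinear Landau damping for the Vlasov–Poisson system in $\mathbb R^3$: the Poisson equilibrium*, Ann. PDE 10 (2024).
11. A. D. Ionescu, B. Pausader, X. Wang, K. Widmayer, *Nonlinear Landau damping and wave operators in sharp Gevrey spaces*, arXiv:2405.04473.
12. L. Landau, *On the vibrations of the electronic plasma*, J. Phys. USSR 10 (1946).
13. H. Li, Q.-H. Nguyen, Z. Xue, *Pointwise wave–damping for linearized Vlasov–Poisson: compactly supported radial equilibria and relativistic applications*, arXiv:2610.26600.
14. C. Mouhot, C. Villani, *On Landau damping*, Acta Math. 207 (2011).
15. Q.-H. Nguyen, D. Wei, Z. Zhang, *A new proof of nonlinear Landau damping for the 3D Vlasov–Poisson system near Poisson equilibrium*, arXiv:2411.18408.
16. T. T. Nguyen, *Landau damping and survival threshold*, arXiv:2305.08672.
17. T. T. Nguyen, *Landau damping below survival threshold*, arXiv:2412.18620.
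18. Y. Wang, M. Xiao, H. Xiong, *Nonlinear Landau damping for the two-species screened Vlasov–Poisson system with large initial distributions*, arXiv:2603.16767.
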